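# The Atiyah–Floer conjecture for the extended moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Manolescu and Woodward defined the symplectic side of the Atiyah–Floer conjecture for the trivial $SU(2)$-bundle over a Heegaard surface. It is a Lagrangian Floer homology $HSI(Y)$ in the extended moduli space. We prove that $HSI(Y;\mathbb F_2)$ is isomorphic to framed instanton homology for every closed three-manifold. We also prove Manolescu and Woodward's form of the Atiyah–Floer conjecture for all homology spheres. Both results come from one identity in quilted Floer homology.

## 1. Introduction

Atiyah [At] asked whether the instanton homology of a homology sphere can be recovered from the two Lagrangians that a Heegaard splitting defines in the moduli space of flat $SU(2)$-connections on the surface. Taubes [Ta] proved this for Euler characteristics.

The moduli space is singular, and the known isomorphisms with Lagrangian Floer homology avoid the singularities by using nontrivial $SO(3)$-bundles. In that setting Dostoglou and Salamon [DS] treated mapping tori, and Xu [Xu] proved a compactness theorem for the neck-stretching approach. The strongest result is that of Daemi, Fukaya and Lipyanskiy [DFL], who proved the conjecture for admissible splittings with embedded Lagrangians. Applied to $Y\#T^3$, it identifies the framed instanton homology $I^\#(Y)$ with Wehrheim and Woodward's torus-summed Floer homology. Wuebben [Wu] studies the compatibility of this isomorphism with cobordisms.

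For the trivial bundle on the Heegaard surface itself, Manolescu and Woodward [MW] constructed a relatively $\mathbb Z/8$-graded invariant $HSI(Y)$. They stated the Atiyah–Floer conjecture as follows.

**Conjecture** [MW, Conjecture 1.2]. *For every integral homology sphere $Y$, the group $HSI(Y)\otimes\mathbb Q$ is isomorphic, as a relatively $\mathbb Z/8$-graded vector space, to Donaldson's instanton homology $\widetilde{HF}(Y)$ of [Do, §7.3.3].*

They also asked how $HSI$ compares with sutured (that is, framed) instanton homology and with Heegaard Floer homology. Cazassus [Ca] defined twisted groups $HSI(Y,w)$ for $w\in H_1(Y;\mathbb Z/2)$. He proved a Künneth formula and an exact triangle, and computed several families. To my knowledge, no general comparison of $HSI$ with a gauge-theoretic homology was known.

All three-manifolds below are closed, connected and oriented.

**Theorem A.** *For every three-manifold $Y$,*
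$$HSI(Y;\mathbb F_2)\cong I^\#(Y;\mathbb F_2)$$
*as relatively $\mathbb Z/4$-graded vector spaces.*

**Theorem B.** *The Manolescu–Woodward conjecture is true. More precisely:*

1. *For every rational homology sphere $Y$ and every $w$, the module $HSI(Y,w)\otimes\mathbb Z[\frac12]$ is free of rank $|H_1(Y;\mathbb Z)|$.*
2. *For every integral homology sphere $Y$, $\dim\widetilde{HF}(Y)=1$.*

Part (2) is a short consequence of a theorem of Frøyshov, so the substance is part (1). Both sides of the conjecture turn out to be one-dimensional, and the information in $HSI$ lies in its torsion. By the two theorems, $HSI$ of a homology sphere is the sum of $\mathbb Z$ and exactly $\frac12(\dim I^\#(Y;\mathbb F_2)-1)$ nontrivial cyclic $2$-groups.

**Corollary C.** *For a field $k$, one has $HSI(Y;k)\cong I^\#(Y;k)$ for all $Y$ if and only if $\operatorname{char}k=2$. There is no field over which $HSI$ agrees with Heegaard Floer homology $\widehat{HF}$ for all $Y$.*

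**Method.** We find a Lagrangian $P$ such that, for every handlebody Lagrangian $Q$ and up to twisting by signs,
$$HSI(Y)\otimes HF(P,Q)\cong I^\#(Y)\otimes HF(P,Q).$$
In characteristic two the extra factor can be nonzero, and we cancel it. In other characteristics the two theories cannot agree on all surgeries on the trefoil, so the extra factor always vanishes. This makes $HSI\otimes\mathbb Z[\frac12]$ invariant under $\pm1$-surgery on genus one knots.

We do not claim that our isomorphisms are natural. We also do not treat the equivariant formulation of [DF], which concerns Floer's irreducible group, or the immersed formulation in [Xu].

## 2. Background

### The spaces

Let $G=SU(2)$, and define $\mu_g:G^{2g}\to G$ by $\mu_g=\prod_i[a_i,b_i]$. Where $\mu_g\ne1$, this map is a submersion and the conjugation action of $SO(3)$ is free. The set
$$Z=\{(a,b):[a,b]=-1\}$$
is a single free orbit. Put
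$$N_g=\{\mu_g\neq-1\},\qquad M_g=\mu_g^{-1}(-1)/SO(3).$$
On $N_g$ write $\mu_g=\exp(2\pi\theta)$ with $|\theta|<\frac12$.

By [AMM] there are invariant two-forms $\omega_g$ on $G^{2g}$ satisfying the *fusion formula*: $\omega_{g+h}-\omega_g-\omega_h$ is bilinear in $d\mu_g$ and $d\mu_h$. The symplectic form on $M_g$ is induced by $\omega_g$. The Huebschmann–Jeffrey form on $N_g$ is $\omega_g$ plus the pullback by $\theta$ of a form independent of $g$, and its moment map is a multiple of $\theta$. We call all these symplectic forms $\omega$.

We use the following facts. The first two are from [MW, §§3–4], and the third is classical [AB].

**(F1)** $N_g$ is simply connected, and $c_1(N_g)$ is divisible by $4$ on spheres. Consider the manifold with boundary
$$\{(\rho,\theta):\mu_g(\rho)=\exp(2\pi\theta),\ |\theta|\le\tfrac12\}.$$
Where $\theta\ne0$, a circle acts by conjugating $\rho$ about the axis $\theta$. Collapsing its orbits in the boundary gives a closed manifold $\bar N_g=N_g\sqcup R_g$. The form $\omega$ extends to it, with $[\omega]=c_1/4$. There is an almost complex structure $J$ on $\bar N_g$, compatible with $\omega$ on $N_g$, for which the *divisor* $R_g$ is a complex hypersurface.

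**(F2)** Along $R_g$, the kernel of $\omega$ is the tangent space to the *null spheres* $\{[x\rho x^{-1},\theta]:x\in G\}$. These spheres are holomorphic and have intersection number $-2$ with $R_g$.

**(F3)** For $g\ge2$, $M_g$ is closed, simply connected and monotone, with $\pi_2=\mathbb Z$ and minimal Chern number $2$. Here too $[\omega]=c_1/4$; the constant is checked in Lemma 4.1.

Thus spheres have area in $\mathbb Z$ in $N_g$, and area in $\frac12\mathbb Z$ in $M_g$.

### The Floer groups

A handlebody $H$ defines an invariant Lagrangian $\operatorname{Hom}(\pi_1H,G)\cong G^g$ in $\mu_g^{-1}(1)\subset N_g$. The group $\{\pm1\}^{2g}$ acts on $N_g$ by changing signs of coordinates. We call all the resulting Lagrangians *handlebody Lagrangians*. For such an $L$, put
$$L^\#=(L\times Z)/SO(3)\subset M_{g+1}.$$

A Heegaard splitting of $Y$, always taken of genus $g\geq1$, gives Lagrangians $L_0,L_1\subset N_g$. By definition $HSI(Y)=HF(L_0,L_1)$, counting strips that avoid $R_g$. To obtain $HSI(Y,w)$, represent $w$ by a curve in the second handlebody, and require holonomy $(-1)^{w\cdot B}$ around the boundary of each meridian disc $B$.

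We quote three results.

**(Q1)** [DFL, Theorem 3] $HF(L_0^\#,L_1^\#)\cong I^\#(Y)$, with relative $\mathbb Z/4$-gradings. The isomorphism is induced by an integral chain map, so it holds over every field.

**(Q2)** [MW, Ca] The groups $HSI(Y,w)$ are invariants, and $HSI(S^3)=\mathbb Z$. If $b_1(Y)=0$, their Euler characteristic is $\pm|H_1(Y)|$. They satisfy the Künneth formula for connected sums. Let $Y_\alpha,Y_\beta,Y_\gamma$ be a surgery triad, $w$ a class in the knot complement, and $\kappa$ the core of the filling in $Y_\alpha$. Then there is an exact triangle of abelian groups
$$\cdots\to HSI(Y_\alpha,w+\kappa)\to HSI(Y_\beta,w)\to HSI(Y_\gamma,w)\to\cdots.$$

**(Q3)** [Sc, §1] If $\operatorname{char}k\neq2$, then $\dim I^\#(\Sigma(2,3,5);k)=1$ and $\dim I^\#(\Sigma(2,3,7);k)=3$.

## 3. Quilted Floer homology

Manolescu and Woodward [MW, §6] adapt the quilted Floer theory of [WW1] to the spaces $\bar N_g$, for simply connected correspondences and embedded compositions. We need finite fundamental groups and compositions that are coverings, so we prove the required statements. We use their argument at the divisor and the Y-quilt of Lekili and Lipyanskiy [LL]. The Fredholm, gluing and orientation theory is the standard one [WW1, WW2].

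### Chains

Let $Q\subset\mu_h^{-1}(1)$ be a compact invariant Lagrangian in $N_h$. By the fusion formula,
$$\Delta\times Q=\{(\rho,(\rho,\sigma)):\rho\in N_g,\ \sigma\in Q\}\subset N_g^-\times N_{g+h}$$
is Lagrangian. Define $Q\times\Delta$ in the same way, with $\sigma$ written first. We call these correspondences and their transposes *stabilizations*.

Both projections of a stabilization are equivariant and preserve $\theta$. Its closure is therefore a smooth $Q$-bundle over $\bar N_g$ that embeds in $\bar N_{g+h}$. It meets the two divisors transversally, in the same co-oriented submanifold. If it meets a product of two null spheres, it does so in the graph of a diffeomorphism. This diffeomorphism preserves orientation, since both normal bundles have degree $-2$.

A *chain* $\underline L$ is a sequence of connected Lagrangian correspondences
$$\mathrm{pt}\to X_1\to\dots\to X_n\to\mathrm{pt},$$
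where each $X_j$ is some $N_g$ or $M_g$, satisfying two conditions.

**(C1)** Each member is a stabilization, or is compact with $\theta=0$ in every $N$-factor. If there is more than one stabilization, there are exactly two. They are then consecutive, of the form $\Delta\times Q:N_g\to N_{g+h}$ and $(Q'\times\Delta)^t:N_{g+h}\to N_h$.

**(C2)** Each member is spin and has finite fundamental group. Every disc in $X_j^-\times X_{j+1}$ with boundary on it has area in $\frac12\mathbb Z$.

Members carry spin structures, and may carry local systems over a field $k$. A *sign system* is a rank one local system with holonomy $\pm1$.

Choose a connection on $\det_{\mathbb C}T\bar X_j$ with Chern form $4\omega$. Over the closure $\bar L$ of a member, the induced connection is flat. Its connection form in the trivialization $\det T\bar L$ is exact, because $H^1(\bar L;\mathbb R)=0$. By Stokes' theorem, the Maslov index of a disc is $8$ times its area. For the same reason there is a real function $a$ on generators such that a quilted strip $u$ from $x$ to $y$ satisfies
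$$\operatorname{ind}u=8E(u)+a(y)-a(x),\qquad E(u)=\int u^*\omega.\tag{1}$$

The parity of the index depends only on $x$ and $y$, because the closures are orientable. For strips avoiding the divisors, the index modulo $4$ depends only on $x$ and $y$. To see this, cap boundary loops with discs and use (C2). This gives a relative $\mathbb Z/4$-grading.

### Compactness

A quilted strip is a strip in the product of the $\bar X_j$. All generators lie in the open set $\mathcal W$ where every $|\theta|<\frac14$. We use small Hamiltonians supported where $|\theta|<\frac14$. We perturb the product almost complex structure only inside $\mathcal W$, and do not require it to remain a product there.

Every quilt enters $\mathcal W$ along its ends. So generic perturbations make all moduli spaces regular, including those of quilts that meet the divisors. The next lemma applies to strips, to continuation maps and their homotopies, and to the Y-quilts below.

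**Lemma 3.1.** *For generic data, the moduli spaces of dimension at most one of quilts avoiding the divisors are compact up to breaking at the strip-like ends. The limits also avoid the divisors.*

*Proof. Step 1: a taming form.* For each $N$-factor, choose a connection $\Theta$ for the free $SO(3)$-action on $\{\mu\ne1\}$. We can arrange that the two pullbacks to each stabilization agree. Indeed, by (C1) this only requires extending a connection from one or two disjoint closed invariant submanifolds.

The form $\langle\Theta,\theta/|\theta|\rangle$ is a multiple of a connection form for the circle action in (F1). Normalize it to have integral $1$ on small positive loops about the divisor $R$. Multiply it by a fixed function of $|\theta|$ that vanishes for $|\theta|\le\frac13$ and equals $1$ near $\frac12$. Call the result $\beta$.

The form $\eta=d\beta$ extends smoothly over $R$. On each null sphere it is a homogeneous form of total integral $2$. Now $\omega(v,Jv)\ge0$, with equality only for $v$ tangent to a null sphere. By compactness, $\omega+\varepsilon\eta$ tames $J$ for small $\varepsilon>0$.

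The forms $\beta$ match along the seams. Hence the closures of the members are Lagrangian for $\omega+\varepsilon\eta$, and $\int u^*\eta=0$ for quilts avoiding the divisors. Formula (1) now bounds the energy, so Gromov compactness applies.

*Step 2: no area is lost.* Let $u$ be the possibly broken principal part of a limit of quilts $u_n$. Suppose some $\omega$-area is lost, in bubbles or at the puncture of a Y-quilt. By (1) and parity, the index drops by at least $2$. Regularity excludes this, unless the $u_n$ are strips of index $2$ and $u$ is constant. That case contradicts the $\mathbb Z/4$-grading.

*Step 3: there are no bubbles of area zero.* A nonconstant bubble of area zero misses $\mathcal W$, so it is holomorphic for the product structure. Each of its factors is then constant or maps into a null sphere. A disc on a compact member is therefore constant. So is a cylinder split off at the puncture, since its limits lie off the divisors. The two halves of a nonconstant disc on a stabilization glue to a map $S^2\to S^2$ of positive degree. Thus the bubbles at a point $z$ of the quilted surface have total $\eta$-area $2d$, where $d\ge1$ if there are any.

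For generic data, the normal derivative of $u$ is nonzero wherever $u$ meets a divisor. Indeed, the vanishing of the normal coordinate and of its derivative imposes four real conditions, whereas the point and the quilt vary in at most three dimensions. This is the jet transversality of [CM, §6], as used in [MW, Lemma 2.3 and Theorem 6.5]. Each intersection therefore has local degree $1$. This includes intersections on a seam, where the two normal coordinates match and each preserves orientation.

Let $B$ be a small disc around $z$, and let $m\in\{0,1\}$ be the local intersection number of $u$ at $z$. Stokes' theorem gives
$$\int_{\partial B}u^*\beta=\lim_n\int_Bu_n^*\eta=\int_Bu^*\eta+2d=\int_{\partial B}u^*\beta-m+2d.$$
Hence $m=2d$, and so $m=d=0$. ∎

It follows as usual that $HF(\underline L;k)$ is defined and is independent of the perturbations. For the chain $(L_0,L_1)$ in $N_g$, it is the Manolescu–Woodward group.

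### Composition

**Proposition 3.2.** *Let $L_{01}:X_0\to X_1$ and $L_{12}:X_1\to X_2$ be consecutive members of a chain $\underline L$. Suppose that $F=L_{01}\times_{X_1}L_{12}$ is transversely cut out, compact and connected. Suppose that the projection $\pi:F\to X_0^-\times X_2$ covers an embedded Lagrangian $L_{02}$, and that replacing the two members by $L_{02}$ gives a chain $\underline L'$.*

*Then there is a sign system $o$ on $F$ such that, for all local systems $\mathcal E_{01},\mathcal E_{12}$,*
$$HF(\dots,(L_{01},\mathcal E_{01}),(L_{12},\mathcal E_{12}),\dots)\cong HF(\dots,(L_{02},\pi_*(\mathcal E_{01}\otimes\mathcal E_{12}\otimes o)),\dots).$$
*For suitable arbitrarily small perturbations, this comes from an isomorphism of complexes that preserves the grading and the filtration by $a$.*

*Proof.* Perturb only the other members, so that the generators of $\underline L'$ are transverse [WW1, Proposition 5.2.1]. The generators of $\underline L$ are then transverse too. Each such generator $x$ consists of a generator $\bar x$ of $\underline L'$ and a lift of its $L_{02}$-component to $F$.

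A Y-quilt is a quilted strip with incoming end $\underline L$ and outgoing end $\underline L'$. Its $X_1$-patch stops at a puncture, where the seams $L_{01},L_{12},L_{02}$ meet. The cyclic sequence $(L_{01},L_{12},L_{02}^t)$ intersects cleanly in $F$, and by (C1) taking closures adds no intersection points. So a finite-energy quilt converges exponentially at the puncture to a point of $F$. We leave this point unconstrained.

Since $F$ is connected, formula (1) and the congruences following it hold for Y-quilts, with an additive constant. Nonconstant Y-quilts are made regular by domain-dependent perturbations on the incoming end.

We check that constant Y-quilts are regular of index zero. An element of the kernel is a holomorphic quilt in vector spaces, with linear Lagrangian seam conditions. It is constant by Stokes' theorem, and it vanishes because it decays at the incoming end.

Using $\omega$, an element of the cokernel becomes a collection of closed vector-valued one-forms, decaying at all ends. The patches are simply connected, so these forms are $d\chi_j$. The $\chi_j$ are antiholomorphic, and their derivatives along the seams lie in the seam Lagrangians. Normalize them to vanish at the incoming end. Then they satisfy the linear condition on every seam that reaches this end. Taking limits at the puncture shows that they satisfy it on $L_{02}$ as well. Stokes' theorem now gives $d\chi_j=0$.

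The orientation line of a Y-quilt is the product of the lines at its two strip-like ends and a line depending only on its limit in $F$ [FOOO, §8.8]. These last lines form $o$.

Define $\Psi$ by counting Y-quilts of index zero that avoid the divisors. Coefficients are transported along $L_{01}$ and $L_{12}$ to the puncture, included as the summand of the pushforward indexed by the limit in $F$, and transported along $L_{02}$. By Lemma 3.1, $\Psi$ is a chain map.

Normalize the function $a'$ of $\underline L'$ so that the additive constant in (1) is zero. The constant quilts then give $a'(\bar x)=a(x)$. A quilt of index zero from $x$ to $y$ has
$$a(x)-a'(y)=8E\ge0,$$
with equality only if it is constant. Up to signs, the constant quilts contribute the tautological isomorphisms $\bigoplus_{\bar x=y}\mathcal E_x\to(\pi_*\mathcal E)_y$. All other terms strictly lower $a$. So $\Psi$ is a filtered isomorphism. ∎

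### Signs and gradings

**Lemma 3.3.** *Twist the differential of $CF(L,L';k)$ by a sign system on the path space whose holonomy on loops of Maslov index $m$ is $(-1)^{m/4}$. Then the dimension of the homology is unchanged.*

*Proof.* Adjoin to $k$ an element $\zeta$ with $\zeta^4=-1$. Let $s(u)$ be the extra sign of a strip $u$ from $x$ to $y$. The quantity $s(u)\zeta^{-\operatorname{ind}u}$ is trivial on loops, so it has the form $b(y)/b(x)$. The new differential is therefore conjugate to $\zeta\partial$. ∎

For $(L_0^\#,L_1^\#)$, the path space has fundamental group $\mathbb Z$, generated by a loop of index $4$. Thus $\dim HF(L_0^\#,L_1^\#;k)$ is the same for all coherent orientations. In particular, our orientations need not be compared with those of [DFL].

A tensor factor cannot in general be cancelled from an isomorphism of $\mathbb Z/4$-graded spaces. We therefore also record the filtration. Work over $\mathbb F_2$ with trivial local systems, give homology the filtration induced by $a$, and form
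$$\sum_{i,s}\dim(\operatorname{gr}_sHF_i)\,[i,s]\ \in\ \mathbb Z[\mathbb Z/4\times\mathbb R].$$
By (1), continuation maps between Hamiltonian perturbations of size $\varepsilon$ raise $a$ by at most $O(\varepsilon)$. So the real exponents converge as the perturbation tends to zero. Call the limit $p(\underline L)$. It is defined up to multiplication by a monomial, and we write $\doteq$ for equality in this sense.

**Lemma 3.4.** *The element $p$ is unchanged by a composition as in Proposition 3.2 with $\pi$ injective. For a chain with a product member, $p(L,L'\times P,Q)\doteq p(L,L')\,p(P,Q)$.*

*Proof.* The first claim follows from Proposition 3.2. For the second, use product data. The complex is then a tensor product, and $a$ is additive.

A subspace of a finite-dimensional filtered space has a complement for which the filtration is a direct sum. Apply this to the boundaries inside the cycles, and to the cycles inside the chains. Each factor becomes a filtered direct sum of its homology and an acyclic complex. Tensoring the two decompositions proves the claim. ∎

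## 4. The comparison identity

Fix $h\ge2$ and define
$$P=\{[a_1,b_1]=[a_2,b_2]=-1,\ b_3=\dots=b_h=1\}\subset N_h.$$
Thus $P\cong Z\times Z\times G^{h-2}$. Write points of $N_{g+h}$ as $(\rho,\sigma)$, with $\rho\in G^{2g}$ and $\sigma=(a_1,b_1,\dots,a_h,b_h)$. Define $D\subset M_{g+1}^-\times N_{g+h}$ by
$$D=\big\{([\rho,a_1,b_1],(\rho,\sigma)):\ \mu_g(\rho)[a_1,b_1]=-1,\ [a_2,b_2]=-1,\ b_3=\dots=b_h=1\big\}.$$

Both $P$ and $D$ are compact and lie in $\{\theta=0\}$. They are regular level sets in a power of $G$, so they are spin. The fusion formula shows that they are isotropic, and they have half the ambient dimension.

The projection $D\to M_{g+1}$ is a fibre bundle. Its fibre over the point with $\rho=(1,\dots,1)$ is a copy of $P$.

Let $\gamma_1,\gamma_2$ generate the fundamental groups of the two factors $Z$ of $P$. Let $\epsilon_1,\epsilon_2$ be the dual sign systems. The system $\epsilon_2$ extends over $D$, using the projection to $(a_2,b_2)$.

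**Lemma 4.1.** *Every disc in $N_h$ bounded by $\gamma_1$ or $\gamma_2$ has area in $\frac12+\mathbb Z$. It therefore has Maslov index $4$ modulo $8$.*

*Proof.* Fixing $a_j,b_j$ for $j\ge2$ gives a copy of the $SO(3)$-bundle $\mu_{g+1}^{-1}(-1)\to M_{g+1}$ inside $D$. Let $S\subset M_{g+1}$ be a sphere with $c_1(S)=2$.

Since $D$ is Lagrangian, a sphere in $D$ has the same area and Chern number in $M_{g+1}$ as in $N_{g+h}$. The class $2S$ lifts to the bundle. Hence the two monotonicity constants agree, and $S$ has area $\frac12$.

The sphere $S$ itself does not lift, because $c_1(N_{g+h})$ is divisible by $4$. So it lifts to a disc of area $\frac12$ bounded by $\gamma_1$. Spheres in $N_{g+h}$ have integral area, and $\sigma\mapsto(1,\dots,1,\sigma)$ embeds $N_h$ symplectically. This proves the claim for $\gamma_1$.

The class $\gamma_1\gamma_2$ is represented by an orbit of a circle subgroup of $SO(3)$. Rotating a path from this orbit to the trivial representation sweeps out a disc. Its area is zero, because the moment map vanishes at both ends of the path. The claim for $\gamma_2$ follows. ∎

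Every correspondence used below is simply connected, or has fundamental group generated by $\gamma_1,\gamma_2$ in a copy of $P$. So all of them satisfy (C2).

Let $Q\subset N_h$ be a handlebody Lagrangian, and suppose $\operatorname{char}k\ne2$. For a sign system $\epsilon$ on $P$, put
$$d(\epsilon)=\dim HF((P,\epsilon),Q;k).$$
By Lemma 4.1, the system $\epsilon_1\epsilon_2$ has holonomy $(-1)^{m/4}$ on a loop of paths of index $m$. Lemma 3.3 therefore gives
$$d(\epsilon\,\epsilon_1\epsilon_2)=d(\epsilon).\tag{2}$$
Set $\delta=d(1)+d(\epsilon_2)$. By (2), $d(\epsilon)+d(\epsilon\epsilon_2)=\delta$ for all four sign systems $\epsilon$.

**Proposition 4.2.** *For any handlebody Lagrangians $L_0,L_1\subset N_g$ and $Q\subset N_h$, the following hold.*

*(a) Over $\mathbb F_2$,* $\quad p(L_0,L_1)\,p(P,Q)\doteq p(L_0^\#,L_1^\#)\,p(P,Q)$.

*(b) If $\operatorname{char}k\ne2$,* $\quad\delta\cdot\dim HF(L_0,L_1;k)=\delta\cdot\dim HF(L_0^\#,L_1^\#;k)$.

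*Proof.* Let $T=(L_1\times\Delta)^t$. Consider the two chains
$$\mathrm{pt}\xrightarrow{L_0}N_g\xrightarrow{\Delta\times P}N_{g+h}\xrightarrow{T}N_h\xrightarrow{Q}\mathrm{pt},$$
$$\mathrm{pt}\xrightarrow{L_0^\#}M_{g+1}\xrightarrow{D}N_{g+h}\xrightarrow{T}N_h\xrightarrow{Q}\mathrm{pt}.$$
Writing compositions from left to right, we claim that
$$L_0\circ(\Delta\times P)=L_0\times P=L_0^\#\circ D,\tag{3}$$
$$(\Delta\times P)\circ T=L_1\times P,\qquad D\circ T=L_1^\#\times P,\tag{4}$$
and that all four compositions are transverse and embedded.

For (3), the correspondences $\Delta\times P$ and $D$ submerse onto their sources and embed in $N_{g+h}$. In each case the preimage of the first Lagrangian is $L_0\times P$.

For the first composition in (4), the submanifolds $N_g\times P$ and $L_1\times N_h$ of $N_{g+h}$ meet transversally in $L_1\times P$.

For the second, note that $\mu_g=1$ on $L_1$. The equations of $D$ therefore restrict on $L_1\times N_h$ to the equations of $P$, which are regular. So the fibre product is transverse and equals $L_1\times P$. It maps to $M_{g+1}\times N_h$ by
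$$(\rho,\sigma)\mapsto([\rho,a_1,b_1],\sigma).$$
This is a diffeomorphism onto $L_1^\#\times P$, because $SO(3)$ acts simply transitively on $Z$. The claim is proved.

By (3), composing the first two members turns both chains into the same chain $(L_0\times P,T,Q)$. By (4), composing the middle two members turns them into $(L_0,L_1\times P,Q)$ and $(L_0^\#,L_1^\#\times P,Q)$. Lemma 3.4 now gives (a).

For (b), observe that every sign system on $\Delta\times P$, or on one of the four fibre products, is pulled back from $P$. Give $D$ the system $\lambda\in\{1,\epsilon_2\}$. Give $\Delta\times P$ the system for which the two compositions in (3) induce the same system on $L_0\times P$. Proposition 3.2 yields
$$\dim HF(L_0,L_1;k)\cdot d(\lambda o)=\dim HF(L_0^\#,L_1^\#;k)\cdot d(\lambda o'),$$
where the sign systems $o,o'$ do not depend on $\lambda$. Summing over the two values of $\lambda$ gives (b). ∎

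## 5. Proof of Theorem A

Take $h=2$ and
$$Q=\{(a,b,b,a):a,b\in G\}.$$
This is the Lagrangian of the handlebody (punctured torus)$\times[0,1]$. It meets $P$ cleanly in $Z\cong SO(3)$, since $-1$ is a regular value of the commutator.

Perturb by a small multiple of a Morse function on $SO(3)$ with four critical points $e_0,\dots,e_3$. Then $e_i$ has degree $i$. After normalization, $a(e_i)\to-i$ as the perturbation tends to zero.

By the grading and (1), a strip of index one either runs from $e_i$ to $e_{i-1}$ with small energy, or runs from $e_0$ to $e_3$. Strips of small energy stay near $P\cap Q$. By Poźniak's theorem [Po], they compute $H_*(SO(3);\mathbb F_2)$. This group is four-dimensional, so their contribution to the differential vanishes. Therefore
$$p(P,Q)\doteq\sum_{i\in I}[i,-i],\qquad I=\{1,2\}\ \text{ or }\ I=\{0,1,2,3\}.$$

In either case, the coefficient of the largest real exponent is a unit of $\mathbb Z[\mathbb Z/4]$. Hence $p(P,Q)$ is not a zero divisor. Proposition 4.2(a) gives
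$$p(L_0,L_1)\doteq p(L_0^\#,L_1^\#).$$
Forgetting the real exponents and applying (Q1) proves Theorem A. ∎

## 6. Vanishing away from the prime 2

Call an embedded torus $T\subset Y$ *odd* if $w\cdot T=1$.

**Lemma 6.1.** *Suppose $(Y,w)$ contains an odd torus and $\operatorname{char}k\ne2$. Then $\dim HSI(Y,w;k)=2d(\epsilon)$ for some $h\geq2$, some handlebody Lagrangian $Q\subset N_h$, and some sign system $\epsilon$. This dimension is divisible by $4$.*

*Proof.* The odd torus $T$ is nonseparating. Attach to $T\times[0,1]$ a one-handle joining its two sides. Attach $h-2$ further one-handles so that the complement of the resulting submanifold $X$ is a handlebody $H'$ of genus $h$.

The manifold $X$ is itself a handlebody $H$ with one two-handle attached. Here $\pi_1H$ is free on $x,y,z,z_3,\dots,z_h$. The two-handle is the thickened top cell of $T$, attached along $[x,y]$. Adding it to $H'$ gives a handlebody $H_1$, and $Y=H\cup H_1$ is a Heegaard splitting of genus $h+1$.

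Its surface is $\partial X$ with a tube added inside a disc. Choose standard generators so that the first $2h$ lie outside that disc and $b_{h+1}$ is the meridian of the tube. The first $2h$ can be chosen to have images
$$x,\ y,\ zyz^{-1},\ zxz^{-1},\ z_3,\ 1,\ \dots,\ z_h,\ 1\tag{5}$$
in $\pi_1X$.

Represent $w$ by a curve in $H_1$. It meets the core of the two-handle an odd number of times. The Lagrangian of $H_1$ is therefore $Q\times S$, where $Q\subset N_h$ is a handlebody Lagrangian of $H'$ and $S=\{b=-1\}\subset N_1$. Put $L=\operatorname{Hom}(\pi_1H,G)$. Proposition 3.2 gives
$$HSI(Y,w;k)=HF(L,Q\times S;k)\cong HF(L,(\Delta\times S)^t,Q;k).$$

Now compose the first two members instead. Their fibre product is
$$F=\{\rho\in L:[\rho(x),\rho(y)]=-1\}\cong Z\times G^{h-1},$$
and it is transversely cut out. Each $\rho\in F$ induces a homomorphism $\pi_1X\to SO(3)$. So the map $\pi:F\to N_h$ is given by the words (5) up to signs, which are constant because $F$ is connected.

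After applying an element of $\{\pm1\}^{2h}$ to both Lagrangians, $\pi$ is a double covering of $P$. Its deck transformation is $\rho(z)\mapsto-\rho(z)$, and both $\gamma_1$ and $\gamma_2$ exchange the sheets. Every sign system on $F$ is pulled back from $P$. Hence
$$\pi_*o=\epsilon\oplus\epsilon\,\epsilon_1\epsilon_2$$
for some $\epsilon$. Proposition 3.2 and (2) give $\dim HSI(Y,w;k)=2d(\epsilon)$.

Finally, $Z\subset G^2$ is disjoint from $G\times1$ and $1\times G$, so it is null-homologous. Thus $P$ is null-homologous in $G^{2h}$, and the complex $CF(P,Q)$ has an even number of generators. So $d(\epsilon)$ is even. ∎

**Theorem 6.2.** *If $(Y,w)$ contains an odd torus, then $HSI(Y,w)$ is a finite $2$-group.*

*Proof.* Let $k=\mathbb Q$ or $k=\mathbb F_\ell$ with $\ell$ odd. Let $\mathcal O=\mathbb Q$ or $\mathbb Z_{(\ell)}$ accordingly. By Lemma 6.1, it suffices to show that $\delta=0$ for every $h$ and $Q$.

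Suppose not. Proposition 4.2(b) and (Q1) then give
$$\dim HSI(Y';k)=\dim I^\#(Y';k)\quad\text{for every }Y'.$$

Let $Y_n$ be $n$-surgery on the right-handed trefoil. Up to orientation, $Y_1=\Sigma(2,3,5)$ and $Y_{-1}=\Sigma(2,3,7)$. By (Q3) and universal coefficients,
$$HSI(Y_1)\otimes\mathcal O\cong\mathcal O,\qquad HSI(Y_{-1})\otimes\mathcal O\not\cong\mathcal O.$$

Put $A=HSI(Y_0,\kappa)\otimes\mathcal O$. The triangle for $Y_0,S^3,Y_{-1}$ shows that $A\ne0$. The triangle for $Y_0,Y_1,S^3$ gives an exact sequence
$$0\to\operatorname{coker}\varphi\to A\to\ker\varphi\to0$$
for some $\varphi:\mathcal O\to\mathcal O$. So $A$ is either $\mathcal O^2$ or a nonzero cyclic torsion module. In both cases $\dim HSI(Y_0,\kappa;k)=2$.

But the capped Seifert surface is an odd torus in $(Y_0,\kappa)$. By Lemma 6.1 the dimension is divisible by $4$, a contradiction. ∎

## 7. Proofs of Theorem B and Corollary C

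### Integral homology spheres

Let $K$ be a knot of genus at most one in a homology sphere $Y$. Then $(Y_0(K),\kappa)$ contains an odd torus. Theorem 6.2 and the exact triangle give
$$HSI(Y_{\pm1}(K))\otimes\mathbb Z[\tfrac12]\cong HSI(Y)\otimes\mathbb Z[\tfrac12].\tag{6}$$

Such surgeries connect every homology sphere to $S^3$. Indeed, $Y$ is obtained by $\pm1$-surgery on a boundary link [Ma]. A boundary link can be turned into an unlink by crossing changes of components with themselves [CF].

Each such crossing change is $\pm1$-surgery on a circle that bounds a disc meeting the link in two oppositely oriented points of one component. Tubing the disc along that component gives a genus one Seifert surface disjoint from the link. So the circle has genus at most one in the surgered homology sphere, with the same Seifert framing. At the end we reach $\pm1$-surgery on an unlink, which is $S^3$.

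By (6), $HSI(Y)\otimes\mathbb Z[\frac12]\cong\mathbb Z[\frac12]$.

### Rational homology spheres

Suppose first that $Y$ is surgery on a link with zero linking numbers and nonzero integral framings $n_i$. We prove part (1) for all $w$ by induction on $\sum|n_i|$, following the usual argument of Ozsváth and Szabó for L-spaces. The case in which all $|n_i|=1$ was just treated.

If $|n_1|\ge2$, the slopes $n_1$, $n_1-\operatorname{sign}n_1$ and $\infty$ form a triad. After inverting $2$, the other two groups in the triangle are free by induction, and their ranks add up to $|H_1(Y)|$. The rank of $HSI(Y,w)$ is at least $|H_1(Y)|$, by its Euler characteristic. So the map between the other two groups has rank zero, and hence vanishes. Therefore $HSI(Y,w)\otimes\mathbb Z[\frac12]$ is free of rank $|H_1(Y)|$.

By a lemma of Ohtsuki [Oh, §2], every rational homology sphere has such a surgery description after connected sum with suitable lens spaces $L(n,1)$. These lens spaces are covered by the case just proved. The Künneth formula now gives part (1).

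### Donaldson's group

Let $(C,d)$ be Floer's rational complex of a homology sphere $Y$. It carries maps $D_1:C\to\mathbb Q$, $D_2:\mathbb Q\to C$ and $U:C\to C$, normalized so that
$$D_1d=0,\qquad dD_2=0,\qquad dU-Ud=D_2D_1.$$
The group $\widetilde{HF}(Y)$ is the homology of $C\oplus\mathbb Q\oplus C[3]$ with differential
$$\tilde d(x,r,y)=(dx,\ D_1x,\ Ux+D_2r-dy).$$

Let $\delta_1,\delta_2$ be the maps induced by $D_1,D_2$ on homology. Since $\delta_2\delta_1=0$, one of them vanishes. Reversing the orientation of $Y$ dualizes the complex and exchanges the two maps. So we may assume $\delta_2=0$, and write $D_2(1)=dz$.

The substitution $y\mapsto y-rz$ identifies the complex with the cone of the chain map
$$(D_1,\ U-zD_1):C\to\mathbb Q\oplus C.$$

Since $\delta_2=0$, Frøyshov's reduced Floer group is the subspace of $H(C)$ killed by all the maps $D_1U^n$. A nonzero multiple $u$ of $U$ acts on it, and $u^2-64$ is nilpotent there [Fr, Theorem 10]. In particular, $U$ is injective on this subspace.

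A class in the kernel of $H(C)\to\mathbb Q\oplus H(C)$ is killed by $D_1$ and by $U$. It therefore lies in the reduced group, and so it is zero. The map is thus injective with one-dimensional cokernel. This proves part (2).

Both sides of the Manolescu–Woodward conjecture are one-dimensional, so they are isomorphic as relatively graded vector spaces. This proves Theorem B. ∎

### Proof of Corollary C

In characteristic two, the isomorphism with $I^\#$ follows from Theorem A. In any other characteristic, $HSI(\Sigma(2,3,7);k)$ has dimension $1$ by Theorem B. Both $I^\#$ and $\widehat{HF}$ of this manifold have dimension $3$, by (Q3) and [OS].

Finally, $\widehat{HF}(\Sigma(2,3,5))=\mathbb Z$ [OS], whereas $\dim I^\#(\Sigma(2,3,5);\mathbb F_2)>1$ by a theorem of Bhat [Bh]. By Theorem A, $HSI$ differs from $\widehat{HF}$ in characteristic two as well. ∎
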